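\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Hyp}{\mathsf{H}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\bary}{\mathrm{bar}}

\begin{document}

\title{Hilbert schemes of points and exotic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

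\begin{abstract}
We prove that the Hilbert schemes of $n\geq 2$ points on two simply connected complex surfaces with $p_g>0$ are diffeomorphic if and only if the surfaces have the same Chern numbers and their canonical classes have the same divisibility. The classification up to homotopy equivalence is the same. In particular, we answer a question of Oguiso and Peternell.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hilbert schemes as manifolds}
Let $X$ be a compact complex surface, and let $n\geq 2$. There are two standard compact spaces of $n$ unordered points on $X$:
\begin{itemize}
\item The symmetric product
\[X^{(n)}=X^n/S_n,\]
which is singular and whose topology depends only on the topology of $X$.
\item The Hilbert scheme
\[X^{[n]}=\{\xi\subset X\mid \dim \xi=0,\ \mathrm{length}(\xi)=n\},\]
which resolves the singularities of $X^{(n)}$ by means of the complex structure of $X$.
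\end{itemize}
The second space is a closed smooth manifold of real dimension $4n$, and one would like to know how much of $X$ it remembers. By Voisin \cite{Voi}, it depends only on the smooth manifold $X$ and the homotopy class of its almost complex structure.

However, homeomorphic surfaces are very often not diffeomorphic. Oguiso and Peternell \cite[Section 9]{OP} considered a homeomorphism between a K3 surface and an elliptic surface of Kodaira dimension one. They asked whether the induced homeomorphism of symmetric products lifts to the Hilbert schemes, or whether the latter are homeomorphic in some other way. This would give an exotic complex structure on a hyperk\"ahler manifold.

\subsection{Classification}
We determine when Hilbert schemes are homeomorphic, and when they are diffeomorphic, for all simply connected surfaces with $p_g>0$ and all $n\geq2$. Let $\mathrm{div}(K_X)$ be the divisibility of the canonical class in $H^2(X,\BZ)$. By Corollary \ref{classification}, two such Hilbert schemes $X^{[n]}$ and $Y^{[n]}$ are diffeomorphic if and only if
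\[c_1^2(X)=c_1^2(Y),\qquad c_2(X)=c_2(Y),\qquad \mathrm{div}(K_X)=\mathrm{div}(K_Y).\]
If these equalities fail, then even the integral cohomology rings are different.

Thus the Hilbert scheme sees exactly one invariant beyond the homeomorphism type of the surface. That invariant gives a negative answer to the question of Oguiso and Peternell, Corollary \ref{OPcor}. All other differences between smooth structures disappear. For instance, once the two surfaces in their question are blown up at a point, the Hilbert schemes become diffeomorphic. Example \ref{example} gives infinitely many pairwise non-diffeomorphic surfaces, of Kodaira dimensions $0$, $1$ and $2$, all of which have the same Hilbert schemes as smooth manifolds.

\subsection{Formally holomorphic homeomorphisms}
The necessity of the three equalities is a computation in cohomology. Most of the work goes into their sufficiency. We call a homeomorphism $g\colon X\to Y$ formally holomorphic if the induced map of tangent microbundles can be deformed to a complex-linear one. Our main result, Theorem \ref{main}, holds for arbitrary compact surfaces. It says that such a $g$ induces a homotopy equivalence $X^{[n]}\to Y^{[n]}$ with trivial normal invariant. If $H_1(X,\BZ)=0$, this equivalence is homotopic to a diffeomorphism.

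A homeomorphism cannot be applied to a non-reduced subscheme. We therefore split a finite set into clusters at several scales, and run the deformation of $g$ as we descend from one scale to the next. The result is a holomorphic embedding of a neighbourhood of the set, which varies continuously with the set. With $n$ points, this gives a map of Hilbert schemes. With $2n$ points, it shows that the square of this map can be made to preserve the complement of the diagonal, which is enough for surgery theory.

\subsection{Geometric genus zero}
For $p_g=0$, our classification is not complete. The intersection lattice with its canonical class determines the diffeomorphism type of $X^{[n]}$ up to at most two possibilities, Corollary \ref{pgzero}, but we do not know whether two possibilities ever occur. In particular, we do not decide whether the Barlow surface and the del Pezzo surface of degree one have diffeomorphic Hilbert schemes.

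\subsection{Relations to other work}
Many invariants of $X^{[n]}$ are known to be insensitive to the smooth structure of $X$. These include the Betti numbers \cite{Got}, the complex cobordism class \cite{EGL}, and the rational cohomology ring, which depends on $H^*(X)$ and $K_X$ \cite{Leh,CG}. For the diffeomorphism type, the strongest earlier result that we know is Voisin's \cite{Voi}, see also \cite{Gri}. It compares Hilbert schemes only when the surfaces are diffeomorphic. The idea of letting local holomorphic data vary with the configuration of points comes from her construction. The nested clusters that we use are a coarse form of the screens of Fulton and MacPherson \cite{FM}.

Homeomorphic simply connected surfaces are $h$-cobordant \cite{Wa64}, so their $n$-fold products are diffeomorphic. This was used, for example, in \cite{CL}. Such diffeomorphisms need not respect the diagonals or the action of $S_n$.

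The closest result in topology is due to Knudsen and Kupers \cite{KK}. They show that embedding calculus depends only on a vector bundle structure on the tangent microbundle, and hence does not distinguish exotic simply connected $4$-manifolds. Formally holomorphic homeomorphisms are the complex version of their formally smooth ones, although our proof does not use embedding calculus. The complex version has an additional obstruction of order two. It comes from Donaldson's involution on homotopy classes of almost complex structures, see \cite{CLO}, and it is the source of the ambiguity for $p_g=0$.

\section{Formally holomorphic homeomorphisms}

\subsection{Preliminaries}\label{prelim}
A \emph{surface} is a connected compact complex manifold of dimension two, with its complex orientation. We always assume $n\geq2$. If $X$ is not projective, $X^{[n]}$ denotes the Douady space. In all cases it is a connected compact complex manifold of dimension $2n$ \cite{Fog}. We write
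\[\pi\colon X^{[n]}\to X^{(n)}\]
for the Hilbert--Chow map, $|\xi|\subset X$ for the support of $\xi$, and $\CO^{[n]}$ for the vector bundle with fibres $H^0(\CO_\xi)$.

We have $\pi_1(X^{[n]})\cong H_1(X,\BZ)$, see \cite[Section 6]{Bea}. If $X$ is simply connected, let $\Lambda_X=H^2(X,\BZ)$ be its intersection lattice. Then
\[H^2(X^{[n]},\BZ)=\Lambda_X\oplus\BZ\delta,\qquad \delta=-c_1(\CO^{[n]}).\]
Here $2\delta$ is the class of the exceptional divisor of $\pi$. A class $\alpha\in\Lambda_X$ is sent to the pullback of the class on $X^{(n)}$ which lifts to $\alpha_1+\dots+\alpha_n$ on $X^n$. We set $\mathrm{div}(K_X)=0$ if $K_X=0$.

We embed each surface smoothly in a Euclidean space and denote the induced distance by $d$. Open and closed balls in the surface are denoted by $B(z,r)$ and $\bar B(z,r)$.

Choose finitely many holomorphic charts $z_i$ covering the surface and a subordinate partition of unity $\chi_i$. For $q$ close to $p$, put
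\[\lambda_p(q)=\sum_i\chi_i(p)\,(dz_i)_p^{-1}\big(z_i(q)-z_i(p)\big)\in T_pX.\]
This is holomorphic in $q$, and its derivative at $q=p$ is the identity. Hence $\lambda_p$ is a holomorphic chart on a ball of uniform radius around $p$, depending smoothly on $p$. We use these charts to identify $TX$ with the tangent microbundle of $X$.

\subsection{Lattices}
Let $\Hyp$ be the hyperbolic plane, that is, the lattice of $S^2\times S^2$.

\begin{lemma}\label{lattice}
Let $X$ be a simply connected surface with $p_g>0$.
\begin{enumerate}
\item We have $b^+(X)\geq3$ and $b^-(X)\geq 2$.
\item There is an orthogonal decomposition $\Lambda_X=\Lambda_0\oplus\Hyp$ with $K_X\in\Lambda_0$.
\item If a simply connected surface $Y$ has the same Chern numbers as $X$ and $\mathrm{div}(K_Y)=\mathrm{div}(K_X)$, then there is an isometry $\Lambda_X\to\Lambda_Y$ taking $K_X$ to $K_Y$.
\end{enumerate}
\end{lemma}

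\begin{proof}
Put $\chi=1+p_g$. We have $b^+=2p_g+1$, and Noether's formula gives $b^-=10\chi-K_X^2-1$. If $X$ is not of general type, then $K_X^2\leq0$. Otherwise $K_X^2<9\chi$ by the Bogomolov--Miyaoka--Yau inequality, since equality occurs only for ball quotients \cite{BHPV}. Hence $b^-\geq\chi\geq2$.

By (1) and the classification of indefinite unimodular lattices, $\Lambda_X$ has a summand $\Hyp\oplus\Hyp$. Identify this summand with the lattice of integral $2\times2$ matrices with quadratic form $2\det$. Acting by $\mathrm{SL}_2(\BZ)\times\mathrm{SL}_2(\BZ)$, we can make the component of $K_X$ diagonal. The antidiagonal matrices then form the copy of $\Hyp$ required in (2).

In (3), the Chern numbers determine $b^\pm$, and the lattice is even if and only if $m=\mathrm{div}(K_X)$ is even. So the lattices are isometric, and we are done if $m=0$. Otherwise $K_X/m$ and $K_Y/m$ are primitive vectors of the same square, which are characteristic exactly when $m$ is odd. By Wall \cite{Wa62}, the isometry group of a unimodular lattice with $b^\pm\geq 2$ is transitive on the primitive characteristic vectors of a given square, and also on the primitive non-characteristic ones.
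\end{proof}

\subsection{Formal complex structures}
By \cite{Kis}, the tangent microbundle of an oriented topological $4$-manifold is classified by a map to $B\mathrm{STop}(4)$, where $\mathrm{STop}(4)$ is the group of orientation-preserving homeomorphisms of $\mathbb R^4$.

\begin{defn}
A \emph{formal complex structure} is a lift of this map to $B\mathrm U(2)$. Let $s_X$ denote the formal complex structure of a surface $X$. An orientation-preserving homeomorphism of surfaces $g\colon X\to Y$ is \emph{formally holomorphic} if the lifts $g^*s_Y$ and $s_X$ are homotopic.
\end{defn}

Inverses and compositions of formally holomorphic homeomorphisms are formally holomorphic. We will use the definition in the following form.

\begin{lemma}\label{isotopy}
If $g\colon X\to Y$ is formally holomorphic, there are $R>0$ and a continuous family of injective maps
\[e_{a,t}\colon\bar B(a,R)\to Y,\qquad (a,t)\in X\times[0,1],\]
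such that $e_{a,t}(a)=g(a)$, the map $e_{a,0}$ is the restriction of $g$, and $e_{a,1}$ is holomorphic.
\end{lemma}

\begin{proof}
A homotopy of lifts gives a complex vector bundle on $X\times[0,1]$ with an isomorphism to the pullback of the tangent microbundle of $X$. Trivialise this bundle along $[0,1]$. We obtain a family of microbundle isomorphisms $\psi_t$ from the tangent microbundle of $X$ to $g^*TY$, such that on the fibre over $a$,
\[\psi_{a,0}=\lambda_{g(a)}\circ g,\qquad \psi_{a,1}=L_a\circ\lambda_a,\]
with $L_a$ complex-linear. Put $e_{a,t}=\lambda_{g(a)}^{-1}\circ\psi_{a,t}$. By compactness, these maps are defined on balls of a uniform radius.
\end{proof}

\subsection{Existence}
We need two results of four-dimensional topology.
\begin{itemize}
\item Freedman's classification \cite[Theorem 10.1]{FQ}. Every unimodular lattice belongs to a closed simply connected topological $4$-manifold. Its Kirby--Siebenmann invariant can be chosen freely if the lattice is odd, and is one eighth of the signature modulo $2$ if it is even. Every isometry between the lattices of two such manifolds with the same Kirby--Siebenmann invariant is induced by a homeomorphism.
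\item The map $\Top(4)/\mathrm O(4)\to\Top/\mathrm O$ is $5$-connected \cite[Theorem 8.7A]{FQ}. In particular,
\begin{equation}\label{topo}
\pi_i(\Top(4)/\mathrm O(4))=0\qquad\text{for }i=0,1,2,4.
\end{equation}
\end{itemize}

\begin{prop}\label{two}
Let $X$ be a simply connected surface.
\begin{enumerate}
\item There are at most two homotopy classes of formal complex structures on $X$ with first Chern class $c_1(X)$.
\item If $p_g>0$, there is an orientation-preserving homeomorphism $\varphi\colon X\to X$ with the following property. If $s$ represents one of these classes, then $s$ and $\varphi^*s$ together represent all of them.
\end{enumerate}
\end{prop}

\begin{proof}
Formal complex structures are sections of a bundle with fibre $F=\mathrm{STop}(4)/\mathrm U(2)$. There is a fibration
\[S^2=\mathrm{SO}(4)/\mathrm U(2)\longrightarrow F\longrightarrow\Top(4)/\mathrm O(4).\]
By \eqref{topo}, $F$ is simply connected, and the maps
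\[\pi_2(S^2)\to\pi_2(F),\qquad \BZ/2=\pi_4(S^2)\to\pi_4(F)\]
are surjective. The first is also injective, because $c_1$ takes the value $\pm2$ on $S^2$.

Let $s$ and $s'$ be sections with the same first Chern class. Their primary difference class lies in the torsion-free group $H^2(X,\BZ)$, and its double is $\pm(c_1(s)-c_1(s'))=0$. So it vanishes. Since $H^3(X,\pi_3(F))=0$, the sections are homotopic over the $3$-skeleton. Hence $s'$ is homotopic to $s$ or to $\bar s$, where $\bar s$ is obtained by modifying $s$ in a ball by the generator of $\pi_4(S^2)$. This proves (1).

For (2), we construct $\varphi$ with $\varphi^*s\simeq\bar s$. Let $C$ be the complement of an open ball in $S^2\times S^2$. By Lemma \ref{lattice}(2) and Freedman's classification, $X$ is homeomorphic to $X_0\#(S^2\times S^2)$ for some topological manifold $X_0$, in such a way that $c_1(X)$ vanishes on $C\subset X$. We give $C$ its standard smooth structure. The product of reflections of the two spheres preserves the orientation and acts by $-1$ on $H^2$. After an isotopy, it gives a diffeomorphism $\varphi$ of $C$ which is the identity near $\partial C$. We extend it to $X$ by the identity.

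Since $C$ is homotopy equivalent to a wedge of $2$-spheres, \eqref{topo} allows us to deform $s$ so that $s|_C$ is an almost complex structure $J$ in the usual sense. It has $c_1(J)=0$, and this determines $J$ up to homotopy. The structures $J$ and $\varphi^*J$ agree near $\partial C$. We have $H^2(C,\partial C)\cong H^2(C)$ and $H^3(C,\partial C)=0$. So the obstruction theory used above shows that $\varphi^*J$ is homotopic relative to $\partial C$ to either $J$ or $\bar J$. It remains to exclude the first case.

Consider $Z=\#^3(S^2\times S^2)$, with $C$ as its last summand. The class $c=(2,4;0,0;0,0)$ is characteristic and satisfies $c^2=16=2e(Z)+3\sigma(Z)$. By Wu's theorem \cite[Section 1.4]{GS}, it is the first Chern class of an almost complex structure $J_Z$. After a homotopy we may assume that $J_Z|_C=J$. In the first case, we would therefore have $\varphi^*J_Z\simeq J_Z$.

On the other hand, an almost complex structure orients the space $H^+(Z)$ of self-dual harmonic forms. Indeed, for a compatible metric the operator $d^*+d^+$ has the same symbol as the complex-linear operator $\bar\partial^*+\bar\partial$, and this orients its determinant line \cite[Section 3]{Don}. The resulting orientation of maximal positive subspaces of $H^2(Z,\mathbb R)$ depends only on the homotopy class of the structure, and it is natural under diffeomorphisms. But $\varphi$ acts on such a subspace with eigenvalues $1,1,-1$. This is a contradiction.
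\end{proof}

\begin{cor}\label{existence}
Consider simply connected surfaces whose pairs $(\Lambda,K)$ are isomorphic.
\begin{enumerate}
\item If $p_g>0$, any two of them are related by a formally holomorphic homeomorphism.
\item In general, among any three of them, two are so related.
\end{enumerate}
\end{cor}

\begin{proof}
By Freedman's classification, the isomorphisms of pairs are induced by homeomorphisms. Use them to pull back all the formal complex structures to one of the surfaces, and apply Proposition \ref{two}.
\end{proof}

\section{Cohomology of Hilbert schemes}

\subsection{An integral}
In this section all surfaces are simply connected. A dot denotes the intersection form of the surface, and $\alpha^2=\alpha\cdot\alpha$.

\begin{lemma}\label{integral}
Let $\gamma\in\Lambda_X$ satisfy $\gamma^2=0$. For $\alpha\in\Lambda_X\otimes\BC$ and $t\in\BC$, we have
\begin{multline*}
\int_{X^{[n]}}(\alpha+t\delta)^{n+1}\gamma^{n-1}\\
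=\frac{(n+1)!}{2}(\alpha\cdot\gamma)^{n-2}\Big((\alpha\cdot\gamma)\big(\alpha^2-2(n-1)t^2\big)+\frac{n-1}{3}\,t^3\,K_X\cdot\gamma\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $V\subset X^n$ be the set of tuples with at least $n-1$ distinct entries. The diagonals $\Delta_{ij}$ are disjoint in $V$, and their normal bundles are pulled back from $TX$. Let $\sigma\colon\widetilde V\to V$ be their blow-up, with exceptional divisor $D=\sum D_{ij}$. Then $\widetilde V/S_n$ is an open subset of $X^{[n]}$. On $\widetilde V$, the class $\delta$ becomes $D$, and $\alpha$ becomes $a=\alpha_1+\dots+\alpha_n$.

Represent $\gamma$ by a connected embedded oriented surface. Its normal bundle is trivial, so parallel copies give closed forms $\gamma^{(1)},\dots,\gamma^{(n-1)}$ in the class $\gamma$ with pairwise disjoint supports. The form $\prod_k\sum_i\gamma^{(k)}_i$ represents $\gamma^{n-1}$ and has compact support in $V$. It is the sum of the $n!$ translates under $S_n$ of
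\[\Gamma=\gamma^{(1)}_1\cdots\gamma^{(n-1)}_{n-1}.\]
The integral is therefore equal to $\int_{\widetilde V}\Gamma\,(a+tD)^{n+1}$.

We have
\[\sigma_*D_{ij}=0,\qquad \sigma_*D_{ij}^2=-[\Delta_{ij}],\qquad \sigma_*D_{ij}^3=\Delta_{ij*}K_X.\]
Higher powers of $D_{ij}$ push forward to classes of degree at least four on the diagonal factor, and these are killed by $\Gamma$. Moreover, $\Gamma$ vanishes on $\Delta_{ij}$ if $i,j<n$. On $\Delta_{in}$, the class $a$ restricts to $\alpha_i+\sum_{j<n}\alpha_j$. Hence
\begin{align*}
\int_V\Gamma\,a^{n+1}&=\frac{(n+1)!}{2}(\alpha\cdot\gamma)^{n-1}\alpha^2,\\
\int_{\Delta_{in}}\Gamma\,a^{n-1}&=2\,(n-1)!\,(\alpha\cdot\gamma)^{n-1},\\
\int_{\Delta_{in}}\Gamma\,a^{n-2}(K_X)_i&=(n-2)!\,(\alpha\cdot\gamma)^{n-2}K_X\cdot\gamma.
\end{align*}
Adding these with the coefficients $1$, $-(n-1)\binom{n+1}{2}t^2$ and $(n-1)\binom{n+1}{3}t^3$ gives the formula.
\end{proof}

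\subsection{Recovering the canonical class}

\begin{prop}\label{recover}
Let $X$ and $Y$ be simply connected surfaces with $b_2(X)\geq4$. If the graded rings $H^*(X^{[n]},\BZ)$ and $H^*(Y^{[n]},\BZ)$ are isomorphic, then there is an isometry $\Lambda_X\to\Lambda_Y$ taking $K_X$ to $K_Y$.
\end{prop}

\begin{proof}
We have $b_2(X)=b_2(Y)$, and we denote this number by $b_2$. Consider the cones
\[Q_X=\{\alpha\in\Lambda_X\otimes\BC\mid\alpha^2=0\},\qquad \CN_X=\{x\in H^2(X^{[n]},\BC)\mid x^{n+1}=0\}.\]
The first is irreducible of dimension $b_2-1\geq3$, and it spans $\Lambda_X\otimes\BC$. The lattice $\Lambda_X$ is indefinite, by Lemma \ref{lattice}(1) if $p_g>0$ and because $b^+=1$ otherwise. Being unimodular, it contains a non-zero isotropic vector. Consequently the integral points of $Q_X$ are Zariski dense, and Lemma \ref{integral} holds for all $\gamma\in Q_X$. Also $Q_X\subset\CN_X$, since $(\alpha_1+\dots+\alpha_n)^{n+1}=0$ on $X^n$ when $\alpha^2=0$.

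Suppose $K_X\neq0$, and let $\alpha+t\delta\in\CN_X$. In Lemma \ref{integral}, one of the factors, which are linear in $\gamma$, must vanish identically. So either $\alpha=0$ or
\[\big(\alpha^2-2(n-1)t^2\big)\alpha+\frac{n-1}{3}t^3K_X=0.\]
If $t=0$, this gives $\alpha\in Q_X$. If $t\neq0$, it gives $\alpha\in\BC K_X$. Thus
\[Q_X\subset\CN_X\subset Q_X\cup(\BC K_X\oplus\BC\delta),\]
and $Q_X$ is the only irreducible component of $\CN_X$ of dimension at least three.

If $K_X=0$, then $X$ is a K3 surface. In this case $\CN_X$ contains all classes isotropic for the Beauville--Bogomolov form \cite{Ver}, so $\dim\CN_X\geq b_2$. It follows that $K_X=0$ if and only if $K_Y=0$, and then both surfaces are K3 and the claim holds.

We may now assume that both canonical classes are non-zero. A ring isomorphism $h$ takes $Q_X$ to $Q_Y$, and hence $\Lambda_X$ to $\Lambda_Y$. As the lattices are unimodular, there are signs $u,v,w\in\{\pm1\}$ and a class $\beta\in\Lambda_X$ such that
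\[h\delta=u\delta+h\beta,\qquad (h\alpha)^2=v\,\alpha^2,\qquad \int_{Y^{[n]}}\circ\,h=w\int_{X^{[n]}}.\]
Put $\alpha_t=\alpha+t\beta$. Applying Lemma \ref{integral} to both surfaces, we obtain
\begin{multline*}
v^{n-2}(\alpha_t\cdot\gamma)^{n-2}\Big(v(\alpha_t\cdot\gamma)\big(v\alpha_t^2-2(n-1)t^2\big)+\frac{n-1}{3}\,u\,t^3K_Y\cdot h\gamma\Big)\\
=w\,(\alpha\cdot\gamma)^{n-2}\Big((\alpha\cdot\gamma)\big(\alpha^2-2(n-1)t^2\big)+\frac{n-1}{3}\,t^3K_X\cdot\gamma\Big)
\end{multline*}
for all $\alpha$, $t$ and all $\gamma\in Q_X$.

We compare the coefficients of powers of $t$. The constant terms give $v^n=w$. The linear terms give
\[(n-1)(\beta\cdot\gamma)\,\alpha^2+2(\alpha\cdot\gamma)(\alpha\cdot\beta)=0.\]
The quadratic form $\alpha^2$ is irreducible, so $\beta\cdot\gamma=0$ for all $\gamma\in Q_X$, and $\beta=0$. The quadratic terms now give $v^{n-1}=w$, so $v=w=1$. The cubic terms give $hK_X=uK_Y$. Hence $uh$ is the required isometry.
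\end{proof}

\section{Classification of Hilbert schemes}

\subsection{Topological invariance}
Let $M$ and $M'$ be closed smooth manifolds. Consider a map $f\colon M\to M'$ together with an isomorphism $b\colon TM\to f^*TM'$. We say that $(f,b)$ is \emph{normally bordant to the identity} if there are a cobordism $W$ from $M$ to $M'$, a map $W\to M'$, and a stable isomorphism of $TW$ with the pullback of $TM'$, which restrict to $(f,b)$ and $(\id,\id)$ on the two ends. For a homotopy equivalence, this implies that the smooth normal invariant is trivial.

\begin{thm}\label{main}
Let $g\colon X\to Y$ be a formally holomorphic homeomorphism of surfaces, and let $n\geq2$. There are a homotopy equivalence
\[f\colon X^{[n]}\to Y^{[n]}\]
and an isomorphism of complex vector bundles $b\colon TX^{[n]}\to f^*TY^{[n]}$, such that
\begin{enumerate}
\item $\pi\circ f$ is homotopic to $g^{(n)}\circ\pi$,
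\item $f^*\CO^{[n]}\cong\CO^{[n]}$ as complex vector bundles,
\item $(f,b)$ is normally bordant to the identity.
\end{enumerate}
If $H_1(X,\BZ)=0$, then $f$ is homotopic to a diffeomorphism.
\end{thm}

The proof occupies Sections \ref{secclusters} and \ref{secproof}. We first deduce the classification.

\begin{cor}\label{classification}
Let $X$ and $Y$ be simply connected surfaces with $p_g(X)>0$, and let $n\geq2$. The following are equivalent:
\begin{enumerate}
\item $X^{[n]}$ and $Y^{[n]}$ are diffeomorphic,
\item $X^{[n]}$ and $Y^{[n]}$ are homeomorphic,
\item $X^{[n]}$ and $Y^{[n]}$ are homotopy equivalent,
\item the graded rings $H^*(X^{[n]},\BZ)$ and $H^*(Y^{[n]},\BZ)$ are isomorphic,
\item $X$ and $Y$ have the same Chern numbers, and $\mathrm{div}(K_X)=\mathrm{div}(K_Y)$.
\end{enumerate}
If they hold, there is a diffeomorphism which preserves the orientation, all Chern classes, and the class $\delta$.
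\end{cor}

\begin{proof}
Each of (1), (2), (3) implies the next condition. By Lemma \ref{lattice}(1), we have $b_2(X)\geq5$, so (4) implies (5) by Proposition \ref{recover}. If (5) holds, Lemma \ref{lattice}(3) and Corollary \ref{existence} give a formally holomorphic homeomorphism. Theorem \ref{main} then gives (1) and the last claim.
\end{proof}

\begin{cor}\label{pgzero}
Fix a lattice $\Lambda$ and a vector $K\in\Lambda$. Among any three simply connected surfaces with $(\Lambda_X,K_X)\cong(\Lambda,K)$, there are two whose Hilbert schemes of $n$ points are diffeomorphic for all $n\geq2$.
\end{cor}

\begin{proof}
Combine Corollary \ref{existence}(2) with Theorem \ref{main}.
\end{proof}

\subsection{Homotopy K3 surfaces}
We can now answer the question of \cite[Section 9]{OP}. This uses only Proposition \ref{recover}.

\begin{cor}\label{OPcor}
Let $X$ be a K3 surface, and let $Y$ be a surface of Kodaira dimension one which is homeomorphic to $X$. For every $n\geq2$, the manifolds $X^{[n]}$ and $Y^{[n]}$ are not homotopy equivalent.
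\end{cor}

\begin{proof}
We have $K_X=0$, while $K_Y\neq0$ in $H^2(Y,\BZ)$.
\end{proof}

\begin{example}\label{example}
Let $E_1$ be an elliptic K3 surface, and let $E_k$ be obtained from it by one logarithmic transformation of multiplicity $k$. These surfaces are simply connected, with $c_1^2=0$ and $c_2=24$, see \cite[Section 3.3]{GS}. After a deformation, we may take them to be projective. Let $X_k$ be the blow-up of $E_k$ at a point. Let $X_0$ be the blow-up at two points of a simply connected minimal surface of general type with $p_g=K^2=1$, see \cite{Cat}. For every $k\geq0$, the canonical class has degree $-1$ on an exceptional curve, and
\[c_1^2(X_k)=-1,\qquad c_2(X_k)=25,\qquad \mathrm{div}(K_{X_k})=1.\]
By Corollary \ref{classification}, for each $n\geq2$ the Hilbert schemes $X_k^{[n]}$ are all diffeomorphic, by diffeomorphisms preserving the Chern classes.

The surfaces themselves are pairwise non-diffeomorphic. Indeed, plurigenera are invariants of the smooth structure \cite{FrM}. The surface $X_0$ is of general type, and $P_m(X_k)=m+1-\lceil m/k\rceil$ for $k\geq1$. By \cite{AA}, the Kodaira dimension of $X_k^{[n]}$ is $2n$ for $k=0$, zero for $k=1$, and $n$ for $k\geq2$.
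\end{example}

\section{Clusters}\label{secclusters}

\subsection{Barycentres and translations}
Throughout this section, we fix a formally holomorphic homeomorphism $g\colon X\to Y$, a family $e_{a,t}$ as in Lemma \ref{isotopy}, and an integer $N\geq1$. The numbers $1,\dots,N$ will be called \emph{levels}.

Let $\mu$ be a non-zero positive measure with finite support in $\bar B(z,r)\subset X$, where $r$ is small. We denote its total mass by $|\mu|$. Let $\bary(\mu)$ be the point of $X$ nearest to the Euclidean centre of mass of $\mu$. It depends continuously on $\mu$, and
\[d(\bary(\mu),z)\leq2r.\]

On $Y$, we define translations using the charts of Section \ref{prelim},
\[\theta_{p,q}(y)=\lambda_p^{-1}\big(\lambda_p(y)+\lambda_p(q)\big).\]
There is $r_Y>0$ such that, for $d(p,q)\leq r_Y$, this is a holomorphic embedding of $B(p,r_Y)$ into $Y$. It depends continuously on $(p,q)$ and satisfies
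\[\theta_{p,q}(p)=q,\qquad\theta_{p,p}=\id.\]

\subsection{Addresses}
Choose $\rho<R/2$ so small that $e_{a,t}$ maps $\bar B(z,\rho)$ into $B(g(z),r_Y/4)$ whenever $d(a,z)\leq\rho$. Let $\varepsilon_0\leq\rho/4$ be a positive number, which we will decrease in a moment.

\begin{defn}
An \emph{address} at $z\in X$ is a sequence $(\tau_j,a_j)_{j=1}^N$ such that
\[\tau_j\geq0,\qquad\sum_j\tau_j=1,\qquad a_j\in\bar B(z,\varepsilon_0).\]
We call $\tau_j$ the \emph{weights} and $a_j$ the \emph{centres}. A level $j$ is \emph{active} if $\tau_j>0$.
\end{defn}

Given an address, let $\mu_j=\sum_{i\leq j}\tau_i[a_i]$, where $[a]$ is the unit mass at $a$. For $0\leq j\leq N$, put
\[E_j=\begin{cases}e_{\bary(\mu_j),\,|\mu_j|}&\text{if }\mu_j\neq0,\\ g&\text{if }\mu_j=0.\end{cases}\]
The maps $E_j$ depend continuously on the address, including where $\mu_j=0$, because $e_{a,t}$ tends uniformly to $g$ as $t\to0$. They pass from $E_0=g$ to the holomorphic map $E_N$. We correct them by translations, so that the $j$-th step does not move the image of $a_j$:
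\[\theta_j=\theta_{E_j(a_j),\,E_{j-1}(a_j)},\qquad G_j=\theta_1\circ\dots\circ\theta_j\circ E_j,\qquad G_0=g.\]

As $\varepsilon_0\to0$, the points $E_j(a_j)$ and $E_{j-1}(a_j)$ tend to $g(z)$, uniformly in $z$ and the address. We choose $\varepsilon_0$ so that every $\theta_j$ is defined on $B(g(z),r_Y/2)$ and moves its points by less than $r_Y/(4N)$. Then all the maps $G_j$ are defined and injective on $\bar B(z,\rho)$. The following properties are immediate from the formulas.
\begin{enumerate}
\item[(A1)] The point $G_j(w)$ is continuous in the address and in $w$. It depends only on $w$ and on the pairs $(\tau_i,a_i)$ with $i\leq j$ active, and not otherwise on $z$.
\item[(A2)] We have $G_j(a_j)=G_{j-1}(a_j)$. If $j$ is not active, then $G_j=G_{j-1}$.
\item[(A3)] The map $G_N$ is holomorphic.
\end{enumerate}

The space of points $z$ with an address is compact. So the maps $G_j$ are uniformly continuous and uniformly injective, in the following sense. There are positive functions $\omega$ and $\kappa$ on $(0,\infty)$, with $\omega$ increasing and $\omega(r)\to0$ as $r\to0$, such that
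\begin{equation}\label{moduli}
\begin{aligned}
d(w,w')\leq r\ &\Longrightarrow\ d(G_j(w),G_j(w'))\leq\omega(r),\\
d(w,w')\geq r\ &\Longrightarrow\ d(G_j(w),G_j(w'))\geq\kappa(r),
\end{aligned}
\end{equation}
for all $z$, all addresses at $z$, all $j$, and all $w,w'\in\bar B(z,\rho)$. We also require \eqref{moduli} to hold for the map $g$ and arbitrary $w,w'\in X$.

We now choose, one after another, positive numbers
\[\varepsilon_0>r_1>\varepsilon_1>r_2>\dots>r_N>\varepsilon_N\]
which satisfy
\begin{equation}\label{scales}
2r_j<\varepsilon_{j-1},\qquad2\varepsilon_j<r_j,\qquad(4N+2)\,\omega(\varepsilon_j)<\kappa(r_j).
\end{equation}
Note that $\varepsilon_1$ can be taken as small as we wish.

\subsection{Cluster structures}

\begin{defn}
A \emph{cluster structure} on a finite set $A\subset X$ consists of weights $\tau_1,\dots,\tau_N\geq0$ with sum $1$ and, for each active level $j$, a map $a_j\colon A\to X$, such that
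\begin{enumerate}
\item[(C1)] $d(z,a_j(z))\leq\varepsilon_j$ for all $z\in A$,
\item[(C2)] $a_j(z)=a_j(z')$ whenever $d(z,z')<r_j$.
\end{enumerate}
\end{defn}

A cluster structure gives an address at every $z\in A$, where the centres at inactive levels are arbitrary. Let $G^z_j$ be the associated maps. We put
\[\Omega(A)=\bigcup_{z\in A}B(z,\varepsilon_N),\qquad G(w)=G_N^z(w)\quad\text{for }w\in B(z,\varepsilon_N).\]
If two of these balls meet, their centres $z,z'$ satisfy $d(z,z')<r_N$. By (C2), they have the same address at all active levels. So $G$ is a well-defined holomorphic map $\Omega(A)\to Y$.

\begin{prop}\label{embedding}
The map $G$ is an open holomorphic embedding. For $z\in A$, it satisfies $d(G(z),g(z))\leq2N\omega(\varepsilon_1)$.
\end{prop}

\begin{proof}
By (A2), (C1) and \eqref{moduli}, we have $d(G^z_i(z),G^z_{i-1}(z))\leq2\omega(\varepsilon_i)$ for every level $i$. Summing over $i\geq j$, we get
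\begin{equation}\label{tail}
d(G^z_N(z),G^z_{j-1}(z))\leq2N\omega(\varepsilon_j).
\end{equation}
For $j=1$, this is the second claim.

It remains to prove injectivity. Let $w\in B(z,\varepsilon_N)$ and $w'\in B(z',\varepsilon_N)$ be distinct, with $z,z'\in A$. Suppose first that $a_j(z)=a_j(z')$ at all active levels. By (C1), both $w$ and $w'$ lie in $\bar B(z,\rho)$. By (A1), $G(w)$ and $G(w')$ are their images under the injective map $G_N^z$, so they are distinct.

Otherwise, let $j$ be the first active level with $a_j(z)\neq a_j(z')$. By (C2), $d(z,z')\geq r_j$. If no level before $j$ is active, then $G^z_{j-1}=G^{z'}_{j-1}=g$. If some level $i<j$ is active, then $d(z,z')\leq2\varepsilon_i\leq\rho$, and $G^{z'}_{j-1}(z')=G^z_{j-1}(z')$ by (A1). In both cases, \eqref{moduli} gives
\[d\big(G^z_{j-1}(z),G^{z'}_{j-1}(z')\big)\geq\kappa(r_j).\]
By \eqref{tail} and \eqref{moduli}, the point $G(w)$ is within $(2N+1)\omega(\varepsilon_j)$ of $G^z_{j-1}(z)$. The same holds for $w'$ and $z'$. By \eqref{scales}, we conclude that $G(w)\neq G(w')$.
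\end{proof}

\subsection{Families}\label{families}
Let $P$ be a compact metric space with a continuous map to $X^{(m)}$. Let $A_p$ be the support of the cycle associated to $p\in P$. A family of cluster structures on the sets $A_p$ is \emph{continuous} if the following two conditions hold.
\begin{itemize}
\item The weights $\tau_j$ are continuous functions on $P$.
\item For each $j$, there is an open set $O_j\subset P$ containing the closed support of $\tau_j$, such that $a_j$ extends to a continuous function on $\{(p,z)\mid p\in O_j,\ z\in A_p\}$ satisfying (C1) and (C2).
\end{itemize}
For such a family, $G_p(w)$ is continuous on the open set $\{(p,w)\mid w\in\Omega(A_p)\}$. Indeed, if $p'$ tends to $p$, every $z\in A_p$ is a limit of points $z'\in A_{p'}$. With a suitable choice of the irrelevant centres, the addresses at $z'$ tend to the address at $z$, and (A1) applies.

We will use two operations on continuous families.
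\begin{itemize}
\item \emph{Restriction.} A cluster structure on $A$ restricts to one on any subset $A'$. The new embedding is the restriction of $G$ to $\Omega(A')$.
\item \emph{Join.} Suppose two families on the same sets $A_p$ use disjoint sets of levels, and have weights $\tau_j$ and $\tau_j'$. The weights $(1-s)\tau_j+s\tau'_j$, together with the centres of both families, define a continuous family over $P\times[0,1]$ which connects them.
\end{itemize}

\begin{lemma}\label{gaps}
Let $I$ be a set of more than $\binom m2$ levels. There is a continuous family of cluster structures over $P=X^{(m)}$ which uses only the levels in $I$.
\end{lemma}

\begin{proof}
For $j\in I$, let $O_j\subset X^{(m)}$ be the open set of cycles such that no distance between two of their points lies in $[\varepsilon_j/2,r_j]$. These intervals are disjoint by \eqref{scales}, and a cycle has at most $\binom m2$ non-zero distances. So the sets $O_j$ cover $X^{(m)}$. Let $\tau_j$ be a subordinate partition of unity.

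For a cycle in $O_j$, the condition $d(z,z')<\varepsilon_j/2$ is an equivalence relation on its support, because $\varepsilon_j<r_j$. Let $a_j(z)$ be the barycentre of the class of $z$, with points counted with their multiplicities. This is continuous over $O_j$, and it satisfies (C1) and (C2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

\subsection{The map}\label{themap}
An open holomorphic embedding $G\colon\Omega\to Y$ induces an open holomorphic embedding $\Omega^{[n]}\to Y^{[n]}$. Here $\Omega^{[n]}\subset X^{[n]}$ is the open set of subschemes supported in $\Omega$. We write $G(\xi)$ for the image of $\xi$ and $dG_\xi$ for the derivative at $\xi$.

Both are continuous in the pair $(G,\xi)$, for the compact-open topology on $G$. To see this, note that in local coordinates a subscheme is a pair of commuting matrices with a cyclic vector, and $G$ acts on the matrices by a Cauchy integral. This gives the continuity of $G(\xi)$. That of $dG_\xi$ follows from the Cauchy estimates. The isomorphism
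\begin{equation}\label{taut}
G^*\colon H^0(\CO_{G(\xi)})\to H^0(\CO_\xi)
\end{equation}
is continuous for the same reason.

Take $N=2\binom{2n}{2}+2$, and divide the levels into two halves. Lemma \ref{gaps} gives two continuous families of cluster structures:
\begin{itemize}
\item one on the sets $|\xi|$, for $\xi\in X^{[n]}$, which uses the first half of the levels and gives embeddings $G^\xi$,
\item one on the sets $|\xi|\cup|\eta|$, for $(\xi,\eta)\in X^{[n]}\times X^{[n]}$, which uses the second half and gives embeddings $G^{\xi,\eta}$.
\end{itemize}
For the second family, we apply the lemma to the cycle $\pi(\xi)+\pi(\eta)\in X^{(2n)}$. We define
\[f(\xi)=G^\xi(\xi),\qquad b_\xi=(dG^\xi)_\xi.\]
Then $f$ is continuous, and $b$ is an isomorphism of complex vector bundles. Part (2) of the theorem follows from \eqref{taut}.

We take $\varepsilon_1$ small. By Proposition \ref{embedding}, for $z\in|\xi|$ the points $G^\xi(z)$ and $g(z)$ are then so close that the segment between them lies in a tubular neighbourhood of $Y$. Project these segments to $Y$, and move all points of the cycle along them simultaneously. This is a homotopy from $\pi\circ f$ to $g^{(n)}\circ\pi$, which proves (1).

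\begin{lemma}\label{equivalence}
The map $f$ is a homotopy equivalence of degree one.
\end{lemma}

\begin{proof}
The maps $\pi$ and $g^{(n)}$ preserve fundamental classes, so $f$ has degree one by (1). Applying the construction to $g^{-1}$, we obtain a map $f'\colon Y^{[n]}\to X^{[n]}$ of degree one. It suffices to show that $f'f$ and $ff'$ are homotopy equivalences.

Each of them is a degree one self-map of a closed oriented manifold whose fundamental group $\Pi$ is finitely generated and abelian. Such a map is surjective on $\Pi$, and hence bijective on it. By Poincar\'e duality, it is then surjective on the homology of the universal cover \cite[Lemma 2.2]{Wa70}. These homology groups are Noetherian $\BZ[\Pi]$-modules, and the kernels of the iterates of the map form an ascending chain of submodules. So the map is also injective on them, and Whitehead's theorem applies.
\end{proof}

\subsection{The diagonal and the normal invariant}
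We recall Atiyah duality \cite{At}. Let $M$ be a closed Riemannian manifold, and let $M^{-TM}$ be the Thom spectrum of its stable normal bundle. Let
\[u_M\colon\BS\to M^{-TM}\]
be the Pontryagin--Thom collapse. We parametrise a tubular neighbourhood of the diagonal $\Delta_M$ by $(y,v)\mapsto(\exp_yv,y)$. The duality pairing $\ev_M$ is the composition
\begin{multline}\label{pairing}
M^{-TM}\wedge M_+=(M\times M)^{-\pr_1^*TM}\\
\longrightarrow(M\times M,\,M\times M\setminus\Delta_M)^{-\pr_1^*TM}\simeq M^{TM-TM}=\Sigma^\infty M_+\longrightarrow\BS,
\end{multline}
where the equivalence is given by excision. Atiyah duality says that
\[\BD_M\colon\pi_0(M^{-TM})\to[\Sigma^\infty M_+,\BS],\qquad\BD_M(u)=\ev_M\circ(u\wedge\id),\]
is an isomorphism, and that $\BD_M(u_M)=1$.

\begin{lemma}\label{criterion}
Let $f\colon M\to M'$ be a homotopy equivalence of closed Riemannian manifolds, with an isomorphism $b\colon TM\to f^*TM'$. Suppose there are a map
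\[\Phi\colon M\times M\to M'\times M'\]
and an isomorphism $\hat b\colon\pr_1^*TM\to\Phi^*\pr_1^*TM'$ with the following properties.
\begin{enumerate}
\item The pair $(\Phi,\hat b)$ is homotopic to $(f\times f,\pr_1^*b)$.
\item We have $\Phi^{-1}(\Delta_{M'})=\Delta_M$. Write $\Phi(y,y)=(h(y),h(y))$.
\item On a tubular neighbourhood of $\Delta_M$, the map $\Phi$ is homotopic to
\[(\exp_yv,\,y)\mapsto\big(\exp_{h(y)}(\hat b_{(y,y)}v),\,h(y)\big),\]
by a homotopy which is constant on $\Delta_M$ and keeps the other points off $\Delta_{M'}$.
\end{enumerate}
Then $(f,b)$ is normally bordant to the identity.
\end{lemma}

\begin{proof}
The pair $(f,b)$ induces a map of Thom spectra $\Th(f,b)$. Put
\[u=\Th(f,b)\circ u_M\in\pi_0(M'^{-TM'}).\]
By the Pontryagin--Thom theorem, we have to show that $u=u_{M'}$.

By (2), the pair $(\Phi,\hat b)$ induces maps between the absolute Thom spectra, and between the relative Thom spectra, in \eqref{pairing} for $M$ and $M'$. By (3), the map on the relative ones is identified with the map $M^{TM-TM}\to M'^{TM'-TM'}$ given by the same isomorphism $\hat b|_{\Delta_M}$ on both copies of $TM$. This is $\Sigma^\infty h_+$, which commutes with the projections to $\BS$. Therefore
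\[\ev_{M'}\circ\Th(\Phi,\hat b)\simeq\ev_M.\]
By (1), we can replace $\Th(\Phi,\hat b)$ by $\Th(f,b)\wedge f_+$. Composing with $u_M\wedge\id$, we obtain
\[f^*\BD_{M'}(u)=\BD_M(u_M)=1=f^*\BD_{M'}(u_{M'}).\]
Both $f^*$ and $\BD_{M'}$ are isomorphisms, so $u=u_{M'}$.
\end{proof}

\subsection{Pairs of subschemes}
We apply Lemma \ref{criterion} to $M=X^{[n]}$ and $M'=Y^{[n]}$. Using the second family of Section \ref{themap}, we put
\[\Phi(\xi,\eta)=\big(G^{\xi,\eta}(\xi),\,G^{\xi,\eta}(\eta)\big),\qquad\hat b_{(\xi,\eta)}=(dG^{\xi,\eta})_\xi.\]
Let us check the three hypotheses.

For (1), restrict the cluster structure on $|\xi|\cup|\eta|$ to $|\xi|$. The restriction and the structure which defines $G^\xi$ use disjoint sets of levels, so we can take their join, as in Section \ref{families}. Applying the resulting embeddings and their derivatives to $\xi$, we deform the first component of $\Phi$ to $f(\xi)$, and $\hat b$ to $b_\xi$. Doing the same on $|\eta|$ deforms the second component to $f(\eta)$.

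For (2), note that one and the same embedding is applied to $\xi$ and $\eta$. By Proposition \ref{embedding}, it is injective on a neighbourhood of both supports. So it sends distinct subschemes to distinct subschemes. We have $h(\eta)=G^{\eta,\eta}(\eta)$.

For (3), the pairs $(\xi,\eta)$ with $|\xi|\subset\Omega(|\eta|)$ form an open neighbourhood of the diagonal. Choose a small tubular neighbourhood inside it. For $\xi=\exp_\eta v$, put $\xi_s=\exp_\eta(sv)$ and consider
\[\Phi_s(\xi,\eta)=\big(G^{\xi_s,\eta}(\xi),\,G^{\xi_s,\eta}(\eta)\big),\qquad s\in[0,1].\]
This is defined because the domain of $G^{\xi_s,\eta}$ contains $\Omega(|\eta|)$. It is constant in $s$ on the diagonal. By Proposition \ref{embedding}, it keeps the other points off the diagonal. We have $\Phi_1=\Phi$, while in tubular coordinates $\Phi_0$ is
\[(\eta,v)\mapsto(h(\eta),\psi_\eta(v)),\qquad\psi_\eta=\exp_{h(\eta)}^{-1}\circ\,G^{\eta,\eta}\circ\exp_\eta.\]
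The maps $\psi_\eta$ are smooth embeddings fixing the origin, and they depend continuously on $\eta$ in the $C^1$-topology. The derivative of $\psi_\eta$ at the origin is $\hat b_{(\eta,\eta)}$. The homotopy $s^{-1}\psi_\eta(sv)$ deforms $\psi_\eta$ to this derivative, as required.

By Lemmas \ref{equivalence} and \ref{criterion}, $(f,b)$ is normally bordant to the identity. This is part (3) of the theorem.

\subsection{Surgery}
Assume that $H_1(X,\BZ)=0$. Then $X^{[n]}$ and $Y^{[n]}$ are simply connected manifolds of dimension $4n\geq8$. A normal bordism gives a degree one normal map
\[W\to Y^{[n]}\times[0,1],\]
which restricts to the homotopy equivalences $f$ and $\id$ on the two ends. The manifold $W$ has odd dimension, and the simply connected surgery obstruction groups vanish in odd dimensions \cite{Bro,Wa70}. So, after surgery on the interior of $W$, this map is a homotopy equivalence and $W$ is an $h$-cobordism. By the $h$-cobordism theorem \cite{Sma}, $W$ is diffeomorphic to $X^{[n]}\times[0,1]$ relative to the first end. The second end gives a diffeomorphism $X^{[n]}\to Y^{[n]}$, and the map $W\to Y^{[n]}$ is a homotopy from $f$ to this diffeomorphism. \qed

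\begin{thebibliography}{BHPV04}

\bibitem[AA03]{AA} D. Arapura and S. Archava, \emph{Kodaira dimension of symmetric powers}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1369--1372.

\bibitem[Ati61]{At} M. F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. \textbf{11} (1961), 291--310.

\bibitem[BHPV04]{BHPV} W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bea83]{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem[Bro72]{Bro} W. Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem[Cat79]{Cat} F. Catanese, \emph{Surfaces with $K^2=p_g=1$ and their period mapping}, Lecture Notes in Math., vol. 732, Springer, 1979, 1--29.

\bibitem[CL97]{CL} F. Catanese and C. LeBrun, \emph{On the scalar curvature of Einstein manifolds}, Math. Res. Lett. \textbf{4} (1997), 843--854.

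\bibitem[CLO97]{CLO} F. Connolly, H. V. L\^e, and K. Ono, \emph{Almost complex structures which are compatible with K\"ahler or symplectic structures}, Ann. Global Anal. Geom. \textbf{15} (1997), 325--334.

\bibitem[CG03]{CG} K. Costello and I. Grojnowski, \emph{Hilbert schemes, Hecke algebras and the Calogero--Sutherland system}, arXiv:math/0310189.

\bibitem[Don87]{Don} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[EGL01]{EGL} G. Ellingsrud, L. G\"ottsche, and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem[Fog68]{Fog} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem[FQ90]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

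\bibitem[FM97]{FrM} R. Friedman and J. W. Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. \textbf{6} (1997), 445--479.

\bibitem[FM94]{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. \textbf{139} (1994), 183--225.

\bibitem[GS99]{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem[G\"ot90]{Got} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990), 193--207.

\bibitem[Gri10]{Gri} J. Grivaux, \emph{Topological properties of punctual Hilbert schemes of almost-complex fourfolds (I), (II)}, arXiv:1001.0114, arXiv:1001.0119.

\bibitem[Kis64]{Kis} J. M. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. \textbf{80} (1964), 190--199.

\bibitem[KK20]{KK} B. Knudsen and A. Kupers, \emph{Embedding calculus and smooth structures}, arXiv:2006.03109.

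\bibitem[Leh99]{Leh} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999), 157--207.

\bibitem[OP17]{OP} K. Oguiso and T. Peternell, \emph{On the homeomorphism type of smooth projective fourfolds}, arXiv:1707.05657.

\bibitem[Sma62]{Sma} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84} (1962), 387--399.

\bibitem[Ver96]{Ver} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. \textbf{6} (1996), 601--611.

\bibitem[Voi00]{Voi} C. Voisin, \emph{On the Hilbert scheme of points of an almost complex fourfold}, Ann. Inst. Fourier \textbf{50} (2000), 689--722.

\bibitem[Wal62]{Wa62} C. T. C. Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962), 328--338.

\bibitem[Wal64]{Wa64} C. T. C. Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. \textbf{39} (1964), 141--149.

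\bibitem[Wal70]{Wa70} C. T. C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\end{thebibliography}

\end{document}
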